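\documentclass[aps,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{Localization Length of Random Banded Matrices with Strong Diagonal
Disorder: Proof of the $\sigma$-Model Formula and Its Leading Correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For random banded matrices of bandwidth $b$ whose diagonal elements
fluctuate on a scale $W\gg1$, the supersymmetric $\sigma$-model predicts
the localization length $l=(\beta/2)\Gamma^2\sum_rJ(r)r^2$. Here
$\Gamma\propto W^{-1}$ is the Breit--Wigner width, $J$ is the variance
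profile and $\beta=1,2$ is the symmetry index. We prove this formula,
with its constant, in the whole range $1\ll W\ll\sqrt b$, for a general
diagonal distribution and a class of profiles with exponential tails. For
the purely exponential profile we also derive rigorously the first term
beyond the saddle-point approximation,
$l=\beta\Gamma^2b^2+\frac32(4-3\beta)b+\dots$, which is the leading
correction for $b^{1/4}\ll W\ll b^{1/2}$. It has opposite signs for real
and for complex matrices.
\end{abstract}
\maketitle

Random banded matrices (RBM), whose independent elements are appreciable
only within a distance $b\gg1$ from the diagonal, are the simplest
ensembles combining random-matrix behavior with a one-dimensional
geometry. The supersymmetric $\sigma$-model predicts that their
eigenfunctions are localized on the scale $b^2$ \cite{FM91}. When all
elements in the band are of comparable size, this scale has now been
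established rigorously for large classes of ensembles, both from the
delocalized side \cite{YY,ER} and from the localized side \cite{Dro}. The
critical window has been described as well \cite{GR}.

A different situation arises in Shepelyansky's model of two interacting
particles in a random potential \cite{Shep}. There the diagonal elements
fluctuate on a scale $W$ much larger than the spectral width of the
off-diagonal part. Jacquod and Shepelyansky \cite{JS} found numerically a
Lorentzian local density of states and sparse eigenfunctions. Fyodorov
and Mirlin \cite{FM95}, and independently Frahm and M\"uller-Groeling
\cite{FMG}, explained these findings by a $\sigma$-model with renormalized
parameters and obtained an explicit localization length
$l\propto b^2/W^2$. Both derivations use a saddle-point approximation.
The neglected fluctuations, of relative order $W^2/b$, were estimated
but not calculated.

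The closest rigorous results concern neighboring models. For chains of
weakly coupled Gaussian unitary blocks the localization scale is known up
to small powers of the block size \cite{TYY,Yin}. The levels of such a
block repel each other, whereas here the diagonal elements are
independent. Full matrices with a strong independent diagonal are well
understood \cite{SW,CEH}, but they have no spatial structure. To our
knowledge, even the order of magnitude $b^2/W^2$ has not been proved in
Shepelyansky's regime.

In this article we prove the formula of Ref.~\cite{FM95} and calculate its
first correction. We grow the matrix one site at a time and follow the
flux escaping through its end. The growth procedure is in the spirit of
Dorokhov and of Mello, Pereyra and Kumar \cite{DMPK}. Trading a mean
self-energy for noise, so that the resolvent becomes almost a martingale,
is an idea borrowed from the flow methods of Refs.~\cite{SW,YY}.

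We consider an $N\times N$ matrix $H_N$, real symmetric ($\beta=1$) or
complex Hermitian ($\beta=2$), with independent elements. The
off-diagonal ones are centered Gaussian, and circularly symmetric if
$\beta=2$. Their variances are $\langle|H_{xy}|^2\rangle=J(x-y)$, where
$J(r)\propto f(r/b)$ and $\sum_{r\ne0}J(r)=1$. The profile $f$ is even and
positive, $\int f=1$, and for $r,r'\ge0$
\begin{equation}\label{f}
|\ln f(r)-\ln f(r')|\le C|r-r'|,\qquad \int_r^\infty f\le Cf(r).
\end{equation}
Thus $f$ has exponential tails, while its shape on a bounded interval is
essentially arbitrary. The diagonal elements have the density
$W^{-1}h(\cdot/W)$, with $h$ bounded and $\int h(t)\ln(1+|t|)\,dt<\infty$.
The energy $E$ is such that $E/W$ lies in a compact interval $\mathcal I$
near which $h$ is positive and $C^2$. Box, Gaussian and Cauchy
distributions are all allowed. Constants $C,c$ depend only on
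$f,h,\mathcal I$.

Put $g(\sigma)=\langle(H_{xx}-E-\sigma)^{-1}\rangle$ for $\im\sigma>0$. The
smoothness of $h$ gives $|g'|\le CW^{-2}$ for $|\sigma|\le cW$. For large
$W$, therefore, $g$ is a contraction near $g(i0)$, and the Pastur equation
\cite{Pas} $m=g(m)$ has a solution with $|m|\le C/W$ and
\begin{equation}
\kappa\equiv\frac\Gamma2\equiv\im m
=\frac\pi W\,h\Big(\frac EW\Big)\big[1+O(W^{-2})\big].
\end{equation}
The prediction of Ref.~\cite{FM95}, written for both symmetry classes, is
\begin{equation}\label{l0}
l_0=\frac\beta2\,\Gamma^2\sum_rJ(r)r^2 .
\end{equation}
Two parameters govern the problem: $\eps=\kappa^2\asymp W^{-2}$ and
$n=b\kappa^2\asymp b/W^2$. Up to a constant, $n$ counts the sites within
one bandwidth whose energy lies within $\Gamma$ of $E$. There are three
regimes:
\begin{itemize}
\item[i)] $\eps\gtrsim1$, the conventional RBM, which we do not discuss;
\item[ii)] $n\ll1$, the perturbative regime, where Eq.~(\ref{l0}) fails;
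\item[iii)] $\eps\ll1\ll n$, that is, $1\ll W\ll\sqrt b$, to which our
results refer.
\end{itemize}
Write $\sG=(H_N-E)^{-1}$. We prove two statements.

(A) {\it Let $W\to\infty$ and $b/W^2\to\infty$, at arbitrary rates. Then,
uniformly in $2\le x\le N$ and $E/W\in\mathcal I$,
\begin{equation}\label{A}
\Big\langle\Big|\ln|\sG_{x1}|+\frac x{l_0}\Big|\Big\rangle
\le\mathcal E\equiv o(1)\frac{xW^2}{b^2}+C\sqrt{\frac{xW^2}{b^2}}+C\ln(bN).
\end{equation}
The normalized eigenfunctions $\Psi_\alpha$, with eigenvalues $E_\alpha$,
obey}
\begin{equation}\label{A2}
\Big\langle\sum_{E_\alpha/W\in\mathcal I}|\Psi_\alpha(1)|^2\,
\Big|\ln\Big|\frac{\Psi_\alpha(x)}{\Psi_\alpha(1)}\Big|
+\frac x{l_0(E_\alpha)}\Big|\Big\rangle\le C\mathcal E .
\end{equation}

(B) {\it Let $f(r)=e^{-|r|}/2$, and let $1/l$ be any limit point of
$-N^{-1}\langle\ln|\sG_{N1}|\rangle$ as $N\to\infty$. If $W$ and $b/W^2$
exceed a constant, then}
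\begin{equation}\label{B}
l=\beta\Gamma^2b^2+\frac32(4-3\beta)\,b
+O\Big(\frac{b^2}{W^4}+W\sqrt b\Big).
\end{equation}

In particular, (A) gives $l/l_0\to1$. The error in (B) is $o(b)$ throughout
the range $b^{1/4}\ll W\ll b^{1/2}$.

We begin the proof by opening the system. From now on $\eps$ is small and
$n\ge1$. Let $\omega(r)=\sum_{s>r}J(s)$, so that $\omega(0)=1/2$. By
Eq.~(\ref{f}), $bJ(r)\asymp\omega(r)$ for $r\geq1$, and hence
$\omega(r+s)\le e^{-c_0s/b}\omega(r)$ for some $c_0>0$. We keep the first
$k$ sites and replace all later ones by their mean self-energy:
\begin{equation}
G_k=(H_k-E-m\Omega_k)^{-1},\qquad
\Omega_k=\diag\big(\omega(k-y)\big)_{y\le k},\qquad
\Phi_k=\kappa^{-1}\im(G_k)_{11}.
\end{equation}
The Ward identity
$G_k-G_k^\dagger=2i\kappa G_k\Omega_kG_k^\dagger
=2i\kappa G_k^\dagger\Omega_kG_k$ shows that
$\Phi_k=\|\Omega_k^{1/2}G_ke_1\|^2$ is the escaping flux.

Consider the step $k-1\to k$, with $k\ge2$ and $\Omega=\Omega_k$. Let
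$\hat G$ be the inverse of the block of $G_k^{-1}$ on the sites $y<k$, and
let $\hat\Phi=\kappa^{-1}\im\hat G_{11}$. Objects defined on $y<k$ are
extended by zero to the site $k$. Set
\begin{equation}
\cG=\kappa\,\Omega^{1/2}\hat G\,\Omega^{1/2},\qquad
p=\hat\Phi^{-1/2}\Omega^{1/2}\hat Ge_1,\qquad
\tilde p=\hat\Phi^{-1/2}\Omega^{1/2}\hat G^\dagger e_1 .
\end{equation}
The Ward identity for $\hat G$ says that $p,\tilde p$ are unit vectors and
\begin{equation}\label{ward}
M\equiv\im\cG=\cG\cG^\dagger=\cG^\dagger\cG,\qquad
S\equiv1+2i\cG\ \text{ is unitary},\qquad p=S\tilde p .
\end{equation}
In particular $\|\cG\|\le1$. Replacing $\hat G$ by $G_k$ or by $G_{k-1}$,
with $\Omega$ and $\hat\Phi$ unchanged, defines $\cG^\pm,p^\pm,\tilde
p^\pm$, respectively. We also put $\phi^+=\Phi_k/\hat\Phi$ and
$\phi^-=\Phi_{k-1}/\hat\Phi$.

The new random variables are $v=H_{kk}-E$ and the Gaussian vector
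$\eta=\sqrt b\,\Omega^{-1/2}(H_{yk})_{y<k}$. Its covariance is
$j=\diag\big(bJ(k-y)/\omega(k-y)\big)_{y<k}$, whose entries lie between
$c$ and $C$. We denote the corresponding averages by $\E_v$ and $\E_\eta$,
and write $\E_k=\E_\eta\E_v$. With $\mu=m/\kappa$, define
\begin{gather}
\delta=\frac{\eta^\dagger\cG\eta}{n}-\frac\mu2,\qquad
R=\frac{\kappa}{v-m-\kappa\delta},\qquad
Y=1+\im\delta=\frac12+\frac{\eta^\dagger M\eta}n,\nonumber\\
u=\cG\eta-\sqrt{n/2}\,e_k,\qquad
\tilde u=\cG^\dagger\eta-\sqrt{n/2}\,e_k,\qquad
\zeta=(\tilde p^\dagger\eta)(\eta^\dagger p),
\end{gather}
as well as $\bar Y=\E_\eta Y$ and $\Theta=\E_\eta\zeta=\tilde p^\dagger jp$.
Note that $\|u\|^2=\|\tilde u\|^2=nY$. The Schur complement formula gives
\begin{equation}\label{plus}
\cG^+=\cG+\frac Rn u\tilde u^\dagger,\quad
p^+=p+\frac Rn(\eta^\dagger p)u,\quad
\tilde p^+=\tilde p+\frac{\bar R}n(\eta^\dagger\tilde p)\tilde u,\quad
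\phi^+=1+\frac{\im R\zeta}n .
\end{equation}
Since $\Omega_{k-1}-\Omega_k=\Omega j/b$ on $y<k$, the resolvent identity
gives
\begin{gather}
\cG^-=\Big(1-\frac\mu b\cG j\Big)^{-1}\cG,\qquad
p^-=\Big(1-\frac\mu b\cG j\Big)^{-1}p,\qquad
\tilde p^-=\Big(1-\frac{\bar\mu}b\cG^\dagger j\Big)^{-1}\tilde p,\nonumber\\
\phi^-=1+\frac{\im\mu\Theta}b+O(b^{-2}).\label{minus}
\end{gather}

The averages over $v$ are explicit. With
$\gamma(\delta)=g(m+\kappa\delta)/\kappa$, so that $\gamma(0)=\mu$, one has
\begin{equation}\label{vav}
\E_vR^{d+1}=\eps\,\frac{\gamma^{(d)}(\delta)}{d!},\qquad
\im R=Y|R|^2,\qquad \E_v|R|^2=\eps\,\frac{\im\gamma}{Y},\qquad |R|\le2 .
\end{equation}
For $\im\delta\ge-1/2$, which always holds here,
\begin{equation}\label{gam}
\im\gamma\le C,\qquad
|\gamma-\mu|\le C\ln(1/\eps)\min(1,\eps|\delta|),\qquad
|\gamma^{(d)}|\le C_d\,\eps(1+|\delta|)\quad(d\ge1).
\end{equation}
Indeed, for $\im\delta\ge-3/4$ the boundedness of $h$ alone gives
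$\im\gamma\le C$, $|\gamma|\le C\ln(1/\eps)$ and $|\gamma'|\le C$. For
$|\delta|\le c/\eps$ we also have $|\gamma'|=|g'|\le C\eps$. Higher
derivatives follow from Cauchy's estimate.

We write $O_*(t)$ for a random variable whose $L^q$ norm is at most $C_qt$
for every $q$. The symbol $\cP$ stands for any nonnegative $O_*(1)$
variable that does not depend on the current $v$. An example is
$|e^\dagger\eta|$, where $e$ is a bounded vector determined by $H_{k-1}$.

Two a priori bounds are needed. First, $p^+$ differs from $p$ by a multiple
of $u$, and $\|u\|^2\ge|p^\dagger u|^2+n/2$. Hence
$\phi^+=\|p^+\|^2\ge1-|p^\dagger u|^2/\|u\|^2$ implies
\begin{equation}\label{inv}
1/\phi^+\le1+2|p^\dagger\cG\eta|^2/n\le\cP .
\end{equation}
Second, we use the lemma of Graf and Vaghi \cite{GV}: if $B$ is a
$d\times d$ matrix with $\im B>0$, then
$\int\det\im[\diag(v_1,\dots,v_d)-B]^{-1}\prod dv_i\le\pi^d$. Every
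principal submatrix of $\hat G$ has this form. Expanding in principal
minors, we get
$\langle\det(1+M)\rangle\le\prod_y[1+C\eps\,\omega(k-y)]\le e^{Cn}$. As
$0\le M\le1$, for small $c$ we have
$\E_\eta e^{c\eta^\dagger M\eta}\le2^{\tr M}\le\det(1+M)$. Thus
\begin{equation}\label{Y}
\langle e^{cnY}\rangle\le e^{Cn},\qquad Y\le\cP,\qquad \tr M\le n\cP .
\end{equation}
The $L^q$ fluctuation of a Gaussian quadratic form is at most $C_q$ times
its Hilbert--Schmidt norm. Consequently $\delta$, and likewise forms such
as $u^\dagger au/n$ with a bounded matrix $a$, differ from their
$\eta$-averages by $O_*(n^{-1/2})$.

We next follow several observables during the growth. For $z>k$ let
$a=\diag\big(bJ(z-y)/\omega(k-y)\big)_{y\le k}$, and let $a'$ correspond to
$z'>k$. Then
\begin{equation}\label{a}
\|a\|\le Cw_k,\qquad w_k\equiv e^{-c_0(z-k)/b},\qquad
\frac1b\sum_{z>k}a=1 .
\end{equation}
For $d=0,1,2$ define
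\begin{gather}
\tau_k(z)=\frac{\tr a\cG^+}n,\qquad
\tau'_k(z)=\frac{\tr(a\cG^+)^2}n,\qquad
\theta_k^{(d)}(z)=\frac{\tilde p^{+\dagger}a(\cG^+a)^dp^+}{\phi^+},\nonumber\\
P_k(z)=\frac{p^{+\dagger}ap^+}{\phi^+},\qquad
T_k(z,z')=\frac{\tr a\cG^+a'\cG^{+\dagger}}n .
\end{gather}
The factors $\hat\Phi$ and the weights $\Omega$ in $a$ and $\cG^+$ cancel in
these expressions. The values at time $k-1$ are therefore given by the same
formulas with $+$ replaced by $-$. For $z=k$ this holds with $a=j$, and by
Eq.~(\ref{minus}) the superscripts may then be dropped at the cost of
$O_*(1/b)$. For example, $\Theta=\theta^{(0)}_{k-1}(k)+O(1/b)$. At time
$k=1$ all the observables are $O(w_1)$.

The key fact is a cancellation. The first-order terms of Eq.~(\ref{minus})
are the $\eta$-averages of those of Eq.~(\ref{plus}), with $R/n$ replaced
by $\mu/b$. The only exception is the $(k,k)$ element of
$u\tilde u^\dagger$. At first order it contributes to $\tau$ alone, because
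$\cG,p,\tilde p$ vanish at the site $k$. Multiplying out, and using
Eqs.~(\ref{inv}) and (\ref{Y}) for the remainders, we find for each
observable $X$
\begin{equation}\label{inc}
X_k-X_{k-1}=\sum\Big(\frac RnQ-\frac\mu b\,\E_\eta Q\Big)+D
+O\Big(w_k\cP\Big[\frac{|R|^2}{n^2}+\frac1{b^2}\Big]\Big).
\end{equation}
The sum contains finitely many terms of the form shown or of the complex
conjugate form. Each $Q$ is independent of $v$, and $|Q|\le w_k\cP$. For
$\tau$ there is one term, with $Q=\tilde u^\dagger au/n$. The term $D$ is
\begin{align}
\tau:&\ \ \mu J(z-k), &
\theta^{(0)}:&\ \ \frac{R^2}n\,\zeta\,\frac{\tilde u^\dagger au}n,\nonumber\\
P:&\ \ \frac{|R|^2}n\,|\eta^\dagger p|^2\,\frac{u^\dagger au}n, &
T:&\ \ \frac{|R|^2}n\,\frac{u^\dagger au}n\,
\frac{\tilde u^\dagger a'\tilde u}n .\label{D}
\end{align}
For $\tau'$, $\theta^{(1)}$ and $\theta^{(2)}$ it is a sum of terms $R^dQ/n$
with $2\le d\le4$. This is because consecutive insertions of $R/n$ are
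joined by a factor $\tilde u^\dagger\cdots u$ of size at most $n\cP$.

Since $\eps/n=1/b$, a term of the sum in Eq.~(\ref{inc}) has the
conditional mean $b^{-1}\E_\eta(\gamma-\mu)Q$. The remainder has the
conditional mean $O_*(w_k/nb)$. Furthermore,
$|X_k-X_{k-1}|\le w_k\cP(|R|/n+1/b)$, and $\E_v|R|^q\le C_q\eps$ for
$q\ge2$. So the conditional variances up to time $k$ sum to
$O_*(w_k^2/n)$, and the $q$th absolute moments sum to $O(w_k^qn^{1-q})$.
The Burkholder--Rosenthal inequality \cite{Bur} bounds the $L^q$ norm of a
martingale by $C_q$ times the $L^q$ norm of the square root of the first
sum, plus $C_q$ times the $q$th root of the second. It gives
\begin{equation}\label{mart}
\cM_k[X]\equiv\sum_{s=2}^k(X_s-\E_sX_s)=O_*(w_kn^{-1/2}).
\end{equation}

Let us show that $\delta$ and $\Theta$ are small. From here on a subscript
indicates the step. Put $\nu_k=n^{-1/2}+e^{-c_0k/2b}$, so that
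$b^{-1}\sum_{s\le k}w_s\nu_s\le Cw_k\nu_k$. For $X=\tau$ we have
$|Q|\le Cw_kY$, and Eq.~(\ref{gam}) yields
\[
|\gamma-\mu|\,Y\le C\eps^{1/4}|\delta|+CY^2\,\mathbf 1(Y>\eps^{-1/2}).
\]
The last term is $O_*(1/n)$ by Eq.~(\ref{Y}). Also
$\delta_z=\tau_{z-1}(z)-\mu/2+O_*(n^{-1/2})$ and
$\sum_{2\le k<z}J(z-k)=1/2+O(e^{-c_0z/b})$. Summing Eq.~(\ref{inc}), we get
\[
\|\delta_z\|_q\le C_q\nu_z+\frac{C\eps^{1/4}}b\sum_{k<z}w_k\|\delta_k\|_q ,
\]
with $C$ independent of $q$. Induction in $z$ gives $\delta_k=O_*(\nu_k)$.
Equation (\ref{gam}) then shows that $\gamma-\mu$ and
$\gamma'(\delta)-\gamma'(0)$ are $O_*(\eps\nu_k)$, and that
$\gamma^{(d)}=O_*(\eps)$ for $d\ge1$. Every term of the sum in
Eq.~(\ref{inc}) thus has the conditional mean $O_*(w_k\eps\nu_k/b)$.

For $X=\theta^{(0)}$ it remains to average $D$:
\[
\E_kD=\frac{\gamma'(0)}b\,\Theta_k\,\E_\eta\frac{\tilde u^\dagger au}n
+O_*\Big(\frac{w_k\eps\nu_k}b\Big).
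\]
The first term is at most
$Cw_kb^{-1}\eps\,(|\Theta_k|+|\bar Y_k-1|)$ in modulus, so the same
induction applies to $\Theta$. For $\tau',\theta^{(1)},\theta^{(2)}$,
Eq.~(\ref{vav}) gives $\E_kD=O_*(w_k\eps/b)$. Altogether,
\begin{equation}\label{small}
\delta_k,\ \Theta_k=O_*(\nu_k),\qquad
\frac{\tr(j\cG)^2}n,\ \ \tilde p^\dagger j(\cG j)^dp=O_*(\nu_k+\eps)
\quad(d=1,2).
\end{equation}
Inserting these bounds back into the sums, we obtain the more precise
relations
\begin{align}
\bar Y_z-1&=\im\cM_{z-1}[\tau(z)]+O_*(\eps\nu_z+e^{-c_0z/b}),\nonumber\\
\Theta_z&=\cM_{z-1}[\theta^{(0)}(z)]+O_*(\eps\nu_z+1/n+e^{-c_0z/b}).
\label{fine}
\end{align}

We now determine the boundary intensities $I_k=p^\dagger jp$ and
$\tilde I_k=\tilde p^\dagger j\tilde p$, which lie between $c$ and $C$.
Introduce the nonnegative kernels $\Lambda_k(z)=\E_\eta u^\dagger au/n$ and
$\tilde\Lambda_k(z)=\E_\eta\tilde u^\dagger a\tilde u/n$. Up to $O_*(1/b)$
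they equal $bJ(z-k)+T_{k-1}(z,k)$ and $bJ(z-k)+T_{k-1}(k,z)$, respectively.
Since $\E_v|R|^2=\eps[1+O_*(\nu_k)]$, summing Eq.~(\ref{inc}) for $T$ and
for $P$ gives
\begin{align}
\Lambda_k(z)&=bJ(z-k)+\frac1b\sum_{s<k}\Lambda_s(z)\tilde\Lambda_s(k)
+O_*(\nu_k),\label{WH}\\
P_k(z)&=\frac1b\sum_{s\le k}I_s\Lambda_s(z)+O_*(w_k\nu_k).\label{ren}
\end{align}
Equation (\ref{WH}) also holds with $\Lambda$ and $\tilde\Lambda$
interchanged. From Eq.~(\ref{a}),
\begin{equation}\label{sum}
\Lambda_k(z)\le Cw_k\bar Y_k,\qquad
\frac1b\sum_{z>k}\Lambda_k(z)=\bar Y_k,\qquad
\frac1b\sum_{z>k}P_k(z)=1,
\end{equation}
and the first two relations hold for $\tilde\Lambda$ too.

In this paragraph and the next, limits are taken in $L^1$ as $\eps\to0$,
$n\to\infty$ and $k/b\to\infty$. On $r\ge0$ define an increasing sequence
of functions by $\lambda_0=f$ and
\[
\lambda_{d+1}(r)=f(r)+\int_0^\infty\lambda_d(t)\lambda_d(t+r)\,dt .
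\]
Their integrals obey $A_0=1/2$ and $A_{d+1}=(1+A_d^2)/2$, so $A_d\uparrow1$.
All the $\lambda_d$, as well as $\Lambda_k$ and $\tilde\Lambda_k$ regarded
as functions of $z/b$, inherit the first condition in Eq.~(\ref{f}). We
claim that for each $d$, uniformly for bounded $r/b$,
\[
\big(\lambda_d(r/b)-\Lambda_k(k+r)\big)_+\to0,
\]
and likewise for $\tilde\Lambda$. For $d=0$ this follows from
$\Lambda_k(z)\ge bJ(z-k)$. For the inductive step, keep only the terms
with $k-s\le Lb$ in Eq.~(\ref{WH}), apply the inequality
$(xy-x'y')_+\le x(y-y')_++y(x-x')_+$ for nonnegative numbers, and let
$L\to\infty$ after taking the limit. By the claim and Eq.~(\ref{sum}),
$\lambda=\lim\lambda_d$ is a probability density with
$\lambda(r)\le Ce^{-c_0r}$. The total mass $\bar Y_k$ of $\Lambda_k$ also
tends to $1$, so the asymptotic lower bound $\lambda$ exhausts it. Thus
$\Lambda_k(k+r)-\lambda(r/b)\to0$ on average over $r$, and by
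equicontinuity uniformly for bounded $r/b$. The same holds for
$\tilde\Lambda$.

The limiting equation for $\lambda$ is the classical Wiener--Hopf
factorization $1-\hat f=|1-\hat\lambda|^2$, so $\lambda$ is the ladder
height density of a random walk with step density $f$ \cite{Fel}.
Expanding the Fourier transforms at the origin gives
$(\int r\lambda)^2=f_2/2$, where $f_2=\int r^2f$. Since
$I_z=P_{z-1}(z)+O(1/b)$, Eq.~(\ref{ren}) becomes
\[
I_z=\frac1b\sum_{s<z}I_s\,\lambda\Big(\frac{z-s}b\Big)+o(1).
\]
Iterating a fixed number $d$ of times replaces $\lambda$ by its convolution
power $\lambda^{*d}$. After standardization these powers converge in $L^1$
to the Gaussian density \cite{Pro}. Hence
$\int|\lambda^{*d}(r+t)-\lambda^{*d}(r)|\,dr\to0$ as $d\to\infty$,
uniformly for bounded $t$. As $I$ is bounded, it follows that
$I_z-I_s\to0$ for bounded $(z-s)/b$. Substituting Eq.~(\ref{ren}) into the
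last relation of Eq.~(\ref{sum}) now gives $1=I_k\int r\lambda+o(1)$. The
argument for $\tilde I$ is identical, with $\tilde p,\tilde u$ in place of
$p,u$. Therefore
\begin{equation}\label{I}
I_k,\ \tilde I_k\ \to\ \sqrt{2/f_2}\,.
\end{equation}

We are ready to calculate the decay of the flux. Put $t=\im(R\zeta)/n$. By
Eq.~(\ref{inv}),
\[
\ln\frac{\Phi_k}{\Phi_{k-1}}=\Big(t-\frac{\im\mu\Theta}b\Big)
-\frac{t^2}2+\frac{t^3}3+O(t^4\cP+b^{-2}).
\]
The bracket has the conditional mean $b^{-1}\im\E_\eta(\gamma-\mu)\zeta$.
Here $\gamma-\mu=\gamma'(0)\delta+O_*(\eps\nu_k^2)$, and Wick's theorem
gives $\E_\eta\zeta\delta=\Theta\,\E_\eta\delta+O(1/n)=O_*(\nu_k^2)$. This
mean is therefore $O_*(\eps\nu_k^2/b)$. Next, Eq.~(\ref{vav}) gives
$\E_vt^2=(2nb)^{-1}[|\zeta|^2/Y+O_*(\eps)]$. The identities
$|R|^2R=(R^2-|R|^2)/2iY$ and $|R|^4=(\im R)^2/Y^2$ show that, up to
relative errors $O_*(\nu_k+\eps)$,
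\begin{equation}\label{Rm}
\E_v|R|^2=\eps,\qquad \E_v|R|^2R=i\eps/2,\qquad \E_v|R|^4=\eps/2 .
\end{equation}
Every Wick pairing in $\E_\eta|\zeta|^2\zeta$ contains a factor $\Theta$,
and $\E_vR^3=O_*(\eps^2)$. Hence $\E_kt^3=O_*(\nu_k+\eps)/n^2b$. Finally
$\E_kt^4\cP=O_*(1/n^3b)$. We arrive at
\begin{equation}\label{drift}
\E_k\ln\frac{\Phi_k}{\Phi_{k-1}}
=-\frac1{4nb}\Big[\E_\eta\frac{|\zeta|^2}Y
+O_*\Big(\eps+\frac{\nu_k}n+\eps n\,e^{-c_0k/b}\Big)\Big].
\end{equation}

Wick's theorem also gives
\begin{equation}\label{zeta}
\E_\eta|\zeta|^2=\frac2\beta I_k\tilde I_k+|\Theta|^2 ,
\end{equation}
where for $\beta=1$ we use that $\tilde p$ is the complex conjugate of $p$.
By Eqs.~(\ref{small}) and (\ref{I}), the main term of Eq.~(\ref{drift})
equals $-[1+o(1)]/(\beta f_2nb)=-[2+o(1)]/l_0$ when $k/b\to\infty$. The
exponential error term sums to $O(\eps)$, and the first $nb$ steps
contribute $O(1)$. Each increment has a second moment $O(1/nb)$, and
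$\langle|\ln\Phi_1|\rangle\le C\ln b$. Summing the conditional means and
the orthogonal martingale increments, we conclude that
\begin{equation}\label{flux}
\big\langle|\ln\Phi_x+2x/l_0|\big\rangle
\le o(1)\,x/l_0+C\sqrt{x/l_0}+C\ln b .
\end{equation}

To return to the closed system we use the fractional moment bound
\cite{AM}. For a Hermitian matrix with independent diagonal elements of
bounded density, the average of $|\sG_{yz}|^{1/2}$ over the diagonal is
bounded uniformly in the off-diagonal elements. Let $\sG'$ be the Green
function with the site $x$ deleted, and put $\psi=\sG'e_1$. Then
\begin{equation}\label{schur}
\sG_{x1}=-\frac{\sum_yH_{xy}\psi_y}{H_{xx}-E-\Sigma},\qquad
\Sigma=\sum_{y,z}H_{xy}\sG'_{yz}H_{zx},\qquad
\langle|\Sigma|^{1/2}\rangle\le CN^2 .
\end{equation}
The bounded density and the logarithmic moment of $H_{xx}$ show that the
logarithm of the modulus of the denominator has $L^1$ norm at most
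$C\ln(bN)$. The numerator is conditionally Gaussian with the variance
$\|F\psi\|^2$, where $F=\diag\big(J(x-y)^{1/2}\big)_{y\neq x}$.

Let $\sG''=(H_{x-1}-E)^{-1}$ and $\psi''=\sG''e_1$, and let $U$ be the block
of elements $H_{zy}$ with $z>x>y$. Then $\psi=\psi''-\sG'U\psi''$, and
$\psi''=\psi+\sG''U^\dagger\psi$ on $y<x$. The elements of $UF^{-1}$ and of
$U^\dagger F^{-1}$ have bounded variances. So the norms of
$F\sG'UF^{-1}$ and $F\sG''U^\dagger F^{-1}$ have moments of order $1/2$
bounded by $CN^3$, and $\ln\|F\psi\|-\ln\|F\psi''\|$ is $O(\ln N)$ in $L^1$.
Finally, with $\Omega=\Omega_{x-1}$ and the Hermitian matrix
$K=\Omega^{1/2}\sG''\Omega^{1/2}$,
\[
b\|F\psi''\|^2\asymp\|\Omega^{1/2}\psi''\|^2,\qquad
\Omega^{1/2}\psi''=(1-mK)\,\Omega^{1/2}G_{x-1}e_1 .
\]
The singular values of $1-mK$ lie between $\kappa/|m|$ and $1+|m|\|K\|$, and
$\langle\|K\|^{1/2}\rangle\le CN^2$. Thus
\begin{equation}\label{cmp}
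\big\langle\big|\ln|\sG_{x1}|^2-\ln\Phi_{x-1}\big|\big\rangle\le C\ln(bN).
\end{equation}
Together with Eq.~(\ref{flux}), this proves Eq.~(\ref{A}).

Equation (\ref{A2}) follows by spectral averaging \cite{SimW}. Write
$\sG_{11}=[H_{11}-\varsigma(E)]^{-1}$. Neither $\varsigma(E)$ nor
$r(E)=\sG_{x1}/\sG_{11}$ depends on $H_{11}$. The eigenvalues solve
$\varsigma(E_\alpha)=H_{11}$, with
$|\Psi_\alpha(1)|^{-2}=\varsigma'(E_\alpha)$ and
$\Psi_\alpha(x)/\Psi_\alpha(1)=r(E_\alpha)$. Changing the integration
variable from $H_{11}$ to $E_\alpha$, we bound the left side of
Eq.~(\ref{A2}) by
\[
\frac CW\int_{W\mathcal I}dE\,\big\langle\big|\ln|r(E)|+x/l_0(E)\big|\big\rangle .
\]
Now use Eq.~(\ref{A}), and the bound on the denominator in
Eq.~(\ref{schur}) for $\ln|\sG_{11}|$. This completes the proof of (A). The
mean total weight in Eq.~(\ref{A2}) tends to $\int_{\mathcal I}h$, because
$\langle\sum_\alpha|\Psi_\alpha(1)|^2(E_\alpha-H_{11})^2\rangle\le1$.

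We turn to the correction (B). For the exponential profile
$\omega(r)=e^{-r/b}/2$. Up to factors $1+O(1/b)$, which are negligible
since $1/b\le\eps$, we then have $j=1$ and $a=e^{-(z-k)/b}$. In particular
$I_k=\tilde I_k=1$. We take $k$ so large that the boundary terms can be
dropped, and write $\simeq$ for equality up to relative errors of order
$\chi=n^{-1/2}+\eps$. Since $Y\geq1/2$,
\begin{equation}\label{exp}
\big\langle|\zeta|^2/Y\big\rangle=\frac2\beta+\langle|\Theta|^2\rangle
-\langle|\zeta|^2(Y-1)\rangle+\langle|\zeta|^2(Y-1)^2\rangle
+O(\eps+n^{-3/2}).
\end{equation}
By Eqs.~(\ref{ward}) and (\ref{small}), $\tr M\simeq n/2$,
$\tr\cG^2=O_*(n\chi)$, and the four vectors $p_d=S^d\tilde p$ with
$d=-1,0,1,2$ are orthonormal up to $O_*(\chi)$. It follows that
$\tilde u^\dagger u/n\simeq1/2$, that
$\tr M^2=\frac12\tr M-\frac12\re\tr\cG^2\simeq n/4$, and that
$p^\dagger Mp=\tilde p^\dagger M\tilde p=(1-\re\Theta)/2\simeq1/2$.

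Consider first $\langle|\Theta|^2\rangle$. By Eq.~(\ref{fine}) we need the
variance of a martingale, which is the sum of the conditional variances of
its increments. By Eqs.~(\ref{plus}) and (\ref{inc}), the fluctuating part
of the increment of $\theta^{(0)}(z)$ is, up to a relative $L^2$ error
$O(\chi)$,
\[
\frac{e^{-(z-k)/b}}n\,\eta^\dagger\Big(RB_1+\frac{R^2}2B_2\Big)\eta ,
\]
where
\[
B_1=p\tilde p^\dagger\cG+\cG p\tilde p^\dagger
=\frac{p_1p_{-1}^\dagger+p_2p_0^\dagger-2p_1p_0^\dagger}{2i},\qquad
B_2=p_1p_0^\dagger .
\]
The traces of $B_1$ and $B_2$ are $O_*(\chi)$, and
$\tr B_1^\dagger B_1\simeq3/2$, $\tr B_2^\dagger B_2\simeq1$,
$\tr B_1^\dagger B_2\simeq-i$. For $\beta=1$ both matrices are symmetric.
We average over $v$ with Eq.~(\ref{Rm}), and then over $\eta$ with Wick's
theorem. The squared conditional mean is smaller by a factor $\eps$, so the
conditional variance is
\[
\simeq\frac{e^{-2(z-k)/b}}{nb}\,\frac2\beta
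\Big(\frac32+\frac18+\frac12\Big).
\]
Since $\sum_{k<z}e^{-2(z-k)/b}\simeq b/2$, we obtain
\begin{equation}\label{c1}
\langle|\Theta|^2\rangle\simeq\frac2\beta\,\frac{17}{16n}.
\end{equation}

For the next term, Eq.~(\ref{fine}) gives $\langle\bar Y-1\rangle=O(\eps)$,
so only the covariance of $|\zeta|^2$ and $Y$ in $\eta$ matters. Gaussian
integration by parts expresses it through the dilation $\eta\to(1+tM)\eta$.
With Eq.~(\ref{zeta}) we find
\[
\mathrm{Cov}_\eta\big(|\zeta|^2,\eta^\dagger M\eta\big)
=\frac1\beta\frac{d}{dt}\Big[\frac2\beta\|(1+tM)p\|^2\|(1+tM)\tilde p\|^2
+|\tilde p^\dagger(1+tM)^2p|^2\Big]_{t=0}\simeq\frac4{\beta^2}.
\]
Hence
\begin{equation}\label{c2}
\langle|\zeta|^2(Y-1)\rangle=\frac4{\beta^2n}+O(\eps+n^{-3/2}).
\end{equation}

For the last term, remove from $\eta$ its projection on the span of $p$ and
$\tilde p$. This changes $Y$ by $O_*(1/n)$ and makes it conditionally
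independent of $\zeta$. The variance of $Y$ in $\eta$ is
$(2/\beta)\tr M^2/n^2\simeq1/(2\beta n)$. The increment of $\im\tau(z)$ has
the fluctuating part $\simeq e^{-(z-k)/b}\im R/2n$, with the conditional
variance $\simeq e^{-2(z-k)/b}/(8nb)$. By Eq.~(\ref{fine}),
$\langle(\bar Y-1)^2\rangle\simeq1/(16n)$. Thus
\begin{equation}\label{c3}
\langle|\zeta|^2(Y-1)^2\rangle\simeq
\frac2\beta\Big(\frac1{2\beta n}+\frac1{16n}\Big).
\end{equation}
Substituting Eqs.~(\ref{exp})--(\ref{c3}) into Eq.~(\ref{drift}) and using
Eq.~(\ref{cmp}), we get
\begin{equation}
\frac1l=\frac1{4\beta nb}\Big[1+\frac1n\Big(\frac98-\frac3{2\beta}\Big)
+O(\eps+n^{-3/2})\Big].
\end{equation}
Since $4nb=\Gamma^2b^2$, this is Eq.~(\ref{B}).

The correction equals $-3b$ for complex matrices and $+3b/2$ for real ones.
For $b^{1/4}\ll W\ll b^{1/2}$, breaking time-reversal symmetry therefore
multiplies $l$ not by $2$, but by $2-[6+o(1)]/(\Gamma^2b)$.

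A heuristic reading, not used above, comes from writing the correction as
$3(2-\beta)b-3\beta b/2$. The first part has the form familiar from wires
with finitely many channels \cite{Bee}. The second can be attributed to
Poisson fluctuations in the number of resonant sites. Indeed, take a
resistor network with the conductances $J(x-y)\rho_x\rho_y$, where
$\rho_x=\im(H_{xx}-E-m)^{-1}$. To second order, the fluctuations of $\rho$
reduce its conductivity by the fraction
$(4\pi n)^{-1}\int dq\,\hat f'(q)^2/[1-\hat f(q)]=3/(8n)$, where
$\hat f(q)=1/(1+q^2)$. This reproduces $-3\beta b/2$.

We close with the limits of these results. The restriction $W\ll\sqrt b$ is
essential. For $x=N$ the numerator in Eq.~(\ref{schur}) has a variance at
least $J(N-1)|\sG'_{11}|^2$, which gives $l\ge cb$ for every $W$, whereas
$l_0\ll b$ in regime ii). The exponential tails of $f$ enter through the
bound $\|j\|\le C$. Our proof therefore does not cover faster decaying
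profiles, such as the sharp band of Ref.~\cite{Shep}. Nor does it address
the participation ratios calculated in Refs.~\cite{FM95,FMG}.

\end{document}
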